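\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[a4paper,width=13cm,height=21cm]{geometry}
\usepackage{theorem}
\usepackage{hyperref}

\theoremstyle{change}
\theorembodyfont{\sl}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\theorembodyfont{\rmfamily}
\newtheorem{Remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\newenvironment{prf}[1]{\trivlist\item[\hskip\labelsep{\bf #1\hspace*{.3em}}]}{~\hspace{\fill}~$\square$\endtrivlist}
\newenvironment{proof}{\begin{prf}{Proof}}{\end{prf}}

\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qbar}{\ol{\Q}}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\frA}{\mathfrak A}
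\newcommand{\calP}{\mathcal P}
\newcommand{\calM}{\mathcal M}
\newcommand{\calX}{\mathcal X}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Ribet sections and small points in families of semi-abelian
varieties\footnote{AMS Classification: 11G50, 14K05, 14G35, 14D07. Key words:
semi-abelian schemes; Ribet sections; relative Manin--Mumford and Bogomolov
conjectures; Betti map; monodromy.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ribet sections contradict the relative Manin--Mumford conjecture for
semi-abelian schemes, which becomes true when special subvarieties replace
subgroup schemes. We study the stronger statement in which points of small
height replace torsion points. It was known when the abelian quotient is
isotrivial or a product of elliptic schemes. We prove it, over bases of any
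dimension, as soon as each simple factor of the quotient is isotrivial, or has
Picard number at least two, or has at least as many moduli as its dimension.
In general, we show that a counter-example must come from a simple abelian
scheme of Picard number one, and that there are at most finitely many of these
in each dimension and degree.

\medskip
\centerline{\textbf{R\'esum\'e}}
\medskip

(Sections de Ribet et petits points dans les familles de vari\'et\'es
semi-ab\'eliennes) Nous d\'emontrons la conjecture de Bogomolov relative,
corrig\'ee pour tenir compte des sections de Ribet, lorsque chaque facteur
simple du quotient ab\'elien est isotrivial, ou de nombre de Picard au moins
deux, ou d\'epend d'au moins autant de modules que sa dimension. En
g\'en\'eral, tout contre-exemple provient d'un sch\'ema ab\'elien simple de
nombre de Picard un, et ceux-ci sont en nombre fini \`a dimension et degr\'e
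fix\'es.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec1}

For torsion points, Conjecture~6.1 of Pink's preprint~\cite{Pink} amounts to
the following prediction:
\begin{quote}
  if a section of a semi-abelian scheme $G\to X$ lies in no proper subgroup
  scheme and has a Zariski dense set of torsion values, then $\dim(X)$ is at
  least the relative dimension of~$G$.
\end{quote}
Bertrand and Edixhoven~\cite{BE} refuted it by means of Ribet sections. They
also showed that these sections sweep out special subvarieties of the
Poincar\'e torsor, which indicates that one should exclude all proper special
subvarieties and not only subgroup schemes. Gu and Huang~\cite{GuHuang}
described these subvarieties in terms of abelian subschemes and Ribet sections,
and stated the corrected conjecture. It is now a theorem of
Nguyen-Dang~\cite{ND}. Before him, semi-abelian surfaces over curves had been
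treated in~\cite{BMPZ}, and abelian schemes by Gao and Habegger~\cite{GH}.

In this article we ask whether subgroup schemes and Ribet sections also account
for all accumulations of points of \emph{small height}. Varieties are
irreducible, quasi-projective and defined over $\Qbar\subset\C$. Let $X$ be a
smooth variety, $A\to X$ an abelian scheme of relative dimension~$g$, and $G$
the extension of $A$ by $\Gm^r$ given by sections $q_1,\ldots,q_r$ of~$A^\vee$.
A section $s$ of $G$ consists of a section $p$ of $A$ and of sections $s_i$ of
the Poincar\'e torsor $\calP$ above the~$(p,q_i)$. Its canonical height at
$x\in X(\Qbar)$ is
\[
\hat h(s(x))=\hat h(p(x))+\sum_{i=1}^r\sum_v n_v\,\bigl|\log\|s_i(x)\|_v\bigr|\,.
\]
Here $\hat h(p(x))$ is the N\'eron--Tate height for a polarisation of~$A$, the
$n_v$ are the normalised local degrees, and the $\|\cdot\|_v$ are the canonical
metrics of the Poincar\'e bundle. This height vanishes exactly at the torsion
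values. We call a section \emph{small} if for every $\varepsilon>0$ its height
is less than $\varepsilon$ on a Zariski dense set. We call $s$
\emph{non-special} if it lies in no proper special subvariety of $G$
dominating~$X$, the special subvarieties being pulled back from the universal
semi-abelian variety as in \cite[Definition~2.1]{ND}. The relative Bogomolov
conjecture, corrected for Ribet sections, reads:
\begin{quote}
  (B)\quad if $s$ is small and non-special, then $\dim(X)\geq g+r$, and the
  torsion values of $s$ are Zariski dense in~$X$.
\end{quote}
For $r=0$ the question goes back to Zhang~\cite{ZhangICM}; see~\cite{DGH},
where the isotrivial case is also treated. Products of elliptic schemes were
settled by DeMarco and Mavraki~\cite{DM} over curves, and by
K\"uhne~\cite{KuhneRBC} in general. Nguyen-Dang~\cite{ND} showed how to pass
from $A$ to~$G$, and so obtained~(B) when $A$ is isotrivial or a product of
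elliptic schemes. We know of no earlier general result that allows $A$ to have
a non-isotrivial simple factor of dimension greater than one.

Words such as simple, isotrivial and Picard number will always refer to the
geometric generic fibre. The \emph{number of moduli} of an abelian scheme is
the dimension of the image of its base in the moduli space.

\begin{Theorem}\label{thm:main}
Statement~(B) holds if each simple factor $A'$ of $A$ satisfies at least one of
the following conditions:
\begin{enumerate}
\item $A'$ is isotrivial;
\item the Picard number of $A'$ is at least~$2$;
\item the number of moduli of $A'$ is at least its relative dimension.
\end{enumerate}
\end{Theorem}

Our second result concerns arbitrary~$A$. Let $\frA_g$ be the universal
principally polarised abelian variety of dimension~$g$ with symplectic level
$3$ structure, with a fixed immersion in a projective space. We call a closed
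subvariety $Y$ of $\frA_g$ \emph{thin} if $\dim(Y)<g$, the abelian scheme
over~$Y$ is simple, and its tautological section is not torsion. We call $Y$
\emph{exceptional} if, in addition, this section is small. The essential
minimum of~$Y$ is the infimum of the $\varepsilon$ for which the points of
N\'eron--Tate height at most $\varepsilon$ are Zariski dense in~$Y$.

\begin{Theorem}\label{thm:exceptions}
\begin{enumerate}
\item If (B) fails for~$s$, then, after an \'etale base change, $A$ has a
simple quotient $A'$, of relative dimension~$g'$, such that the image of $p$ in
$A'$ defines a dominant map from $X$ to an exceptional subvariety
of~$\frA_{g'}$.
\item The abelian scheme over an exceptional subvariety is non-isotrivial and
has Picard number~$1$.
\item For all $g$ and $\Delta$ there is an $\varepsilon>0$ such that only
finitely many thin subvarieties of $\frA_g$ of degree at most~$\Delta$ carry a
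non-isotrivial abelian scheme and have essential minimum less
than~$\varepsilon$. In particular, only finitely many exceptional subvarieties
of $\frA_g$ have degree at most~$\Delta$.
\end{enumerate}
\end{Theorem}

Here is the plan of the article. Section~\ref{sec2} collects what we need on
Betti coordinates and monodromy. In Section~\ref{sec3} we show that small points
tie the derivative of the Betti map to the weights of the monodromy
representation; this is the main new ingredient. We use it in
Section~\ref{sec4} to bound the Picard number of a minimal counter-example, and
in Section~\ref{sec5} to show that counter-examples cannot move in a family. In
Section~\ref{sec6} we return to semi-abelian schemes and prove the two
theorems.

\begin{Remark}
We do not prove~(B) in full. What is missing is that the finite sets of
exceptional subvarieties in Theorem~\ref{thm:exceptions} are empty.
\end{Remark}

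\begin{Remark}
Several ideas below are borrowed. Comparing two limit measures of small points
is the method of Ullmo~\cite{Ullmo} and Zhang~\cite{Zhang}. Obtaining these
measures by varying the polarisation comes from \cite{DM} and~\cite{KuhneRBC},
and Mavraki and Schmidt~\cite{MS} did this on fibre powers of dynamical systems.
Letting monodromy act on only one of the holomorphic and antiholomorphic
variables is due to Andr\'e, Corvaja and Zannier~\cite{ACZ}, and is also used
in~\cite{KuhneRBC}. Lemma~\ref{lem:position} adapts an argument of
Gao~\cite{GaoBetti}. The passage from $A$ to $G$ is quoted from~\cite{ND}.
\end{Remark}

\begin{Remark}
Pink's general conjecture on unlikely intersections is proved for abelian
varieties over $\Qbar$ in~\cite{OpenAI}. The bibliography of~\cite{Smith} lists
a preprint, which we have not seen, whose title announces it for mixed Shimura
varieties. That conjecture concerns exact intersections. As far as we know it
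does not imply~(B), and we do not use it.
\end{Remark}

\section{Betti coordinates and monodromy}\label{sec2}

Until Section~\ref{sec6} we only consider an abelian scheme $A\to X$ and a
section~$p$. Our statements are not affected if we replace $X$ by a variety that
is \'etale over it, $A$ by an isogenous scheme, or $p$ by a non-zero multiple.
So we assume that $A$ is principally polarised, with level structure, and that
all endomorphisms of its geometric generic fibre are defined over~$X$. We say
that $p$ \emph{generates} $A$ if no non-zero multiple of $p$ lies in a proper
abelian subscheme. We put $d=\dim(X)$ and $E=\End(A)\otimes\R$. An element of
$E$ is \emph{symmetric} if the Rosati involution fixes it. The symmetric
elements form a space whose dimension is the Picard number of~$A$.

\subsection{Betti coordinates}\label{sec:betti}
Let $\wt X$ be the universal cover of~$X(\C)$. On $\wt X$ we identify all
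$\mathrm H_1(A_x,\R)$ with one vector space~$V$, on which the polarisation gives
an alternating form~$\psi$. An abelian subscheme $B$ gives a subspace $V(B)$
of~$V$. Let $F_x$ be the kernel of $V_\C\to\Lie A_x$. Then
$V_\C=F_x\oplus\ol{F_x}$, and we identify $\Lie A_x$ with~$\ol{F_x}$. For the
right choice of sign, the hermitian form
$\langle v,w\rangle=\pm i\psi(v,\ol w)$ is positive definite on every
$\ol{F_x}$ and negative definite on every~$F_x$.

Choose a holomorphic logarithm of $p$ on~$\wt X$, and let $\Phi_x\subset V_\C$
be the coset of $F_x$ above its value at~$x$. As $F_x\cap\ol{F_y}=0$ for all
$x$ and~$y$, we can define $b(x,y)\in V_\C$ by
\begin{equation}\label{eq:b}
\Phi_x\cap\ol{\Phi_y}=\{b(x,y)\}\,.
\end{equation}
This function is holomorphic in~$x$, and $b(y,x)=\ol{b(x,y)}$. The real vector
$b(x):=b(x,x)$ is the vector of \emph{Betti coordinates} of~$p(x)$. The
derivative of $b(\cdot,x)$ at $x$ is a $\C$-linear map
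\[
\partial b\colon T_xX\longrightarrow \ol{F_x}=\Lie A_x\,,
\]
and the derivative of $x\mapsto b(x)$ is $db=\partial b+\ol{\partial b}$. We
denote the image of $\partial b$ by~$I_x$. The maximum of $\dim(I_x)$ is the
\emph{Betti rank} $\ell(p)$; it is half the maximal real rank of~$db$. We call
$p$ \emph{non-degenerate} if $\ell(p)=d$.

For $u$ symmetric, let $\omega_u$ be the $(1,1)$-form $\psi(u\,db,db)$. In local
coordinates, the density of $\omega_u^d$ is a constant multiple of
$\det\langle u\,\partial_ib,\partial_jb\rangle$. For a subspace $I$ of
$\Lie A_x$, we write $\det(u|I)$ for the determinant of the form
$\langle u\,\cdot,\cdot\rangle$ in an orthonormal basis of~$I$. Thus, wherever
$\partial b$ is injective,
\begin{equation}\label{eq:ratio}
\omega_u^d=\det(u|I_x)\cdot\omega_1^d\,.
\end{equation}

\subsection{Three known results}\label{sec:known}
For an abelian subscheme $B$ of~$A$, let $X_B$ be the closure of the image of
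$X$ in the universal abelian variety under the map that classifies $A/B$ (up to
an isogeny) and the image of~$p$. We write $\dim(B)$ for the relative dimension.

\smallskip\noindent
\emph{Gao's formula} (\cite[Theorem~1.1]{GaoBetti}). If $p$ generates~$A$, then
\begin{equation}\label{eq:gao}
\ell(p)=\min_B\,\bigl(\dim(B)+\dim(X_B)\bigr)\,.
\end{equation}

\noindent
\emph{Ax--Schanuel} (\cite[Theorem~3.5]{GaoAS}). Let $Z$ be a connected, locally
closed complex submanifold of the universal cover $\C^g\times\HH_g$
of~$\frA_g(\C)$. Let $Y$ be the Zariski closure over $\C$ of its image, and $W$
the smallest bi-algebraic subvariety containing~$Y$. Then
\begin{equation}\label{eq:AS}
\dim(Y)-\dim(Z)\geq\dim(W)-\dim(Z^{\mathrm{Zar}})\,.
\end{equation}
Over a finite cover of its image in the moduli space, $W$ is the translate of an
abelian subscheme $B$ by a torsion section and a constant section
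(\cite[Proposition~5.3]{GaoBetti}). So the Betti coordinates are constant modulo
$V(B)$ on the corresponding irreducible component of the inverse image of~$W$.

\smallskip\noindent
\emph{Equidistribution} (\cite[Theorem~6.2.3]{YZ}; see also~\cite{KuhneEq}). Let
$p$ be non-degenerate, and let $u\in\End(A)$ be symmetric and positive, so that
it defines a polarisation. Let $k\subset\C$ be a totally imaginary number field
of definition of these data. Let $(x_n)$ be a sequence in $X(\Qbar)$ that is
\emph{generic} (each proper closed subset contains only finitely many terms),
along which the height of $p$ for this polarisation tends to~$0$. Then the
orbits of the $x_n$ under $\mathrm{Gal}(\Qbar/k)$ equidistribute in $X(\C)$ for
the probability measure proportional to~$\omega_u^d$.

\subsection{The monodromy group}\label{sec:monodromy}
For each deck transformation $\sigma$ of~$\wt X$, analytic continuation of the
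periods and of the logarithm gives an affine automorphism $\gamma_\sigma$ of $V$
with $\Phi_{\sigma x}=\gamma_\sigma\Phi_x$. These form the monodromy group of
the $1$-motive $[\Z\to A]$ given by~$p$. Let $\wt N$ be its Zariski closure,
which we may assume connected, and let $N\subset\mathrm{Sp}(V,\psi)$ be the
group of its linear parts. Let $J_x$ be the complex structure on $V$ at~$x$, and
$K_x$ the identity component of its centraliser in~$N(\R)$.

We recall three facts. First, $N$ is semi-simple, and $V^N$ is the homology of
the largest isotrivial abelian subscheme of~$A$ (\cite[Sections~4.1 and
4.2]{HodgeII}). Second, the generic Mumford--Tate group of the $1$-motive
normalises~$\wt N$ (\cite[Theorem~1 and Lemma~5]{Andre}). Third, $V$ has Hodge
type $\{(-1,0),(0,-1)\}$, and therefore each irreducible $N_\C$-submodule of
$V_\C$ is a tensor product of minuscule or trivial representations of the simple
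factors (\cite[Section~1.3]{DeligneVS}, \cite[Section~3]{Serre}). This means
that its weights form a single orbit of the Weyl group.

\begin{Lemma}\label{lem:monodromy}
Let $C$ be the commutant of $N$ in~$\End_\R(V)$; it contains~$E$.
\begin{enumerate}
\item The group $K_x$ is compact and acts unitarily on $\Lie A_x$. Its maximal
tori are maximal tori of~$N$. For $\gamma$ in~$K_x$, the affine map
$b(x)+v\mapsto b(x)+\gamma v$ lies in~$\wt N(\R)$.
\item Every weight space in $V_\C$ of a maximal torus of $N$ is a simple
$C\otimes\C$-module.
\item The central idempotents of $C$ are symmetric elements of~$E$.
\item If $C$ is a simple algebra and $A$ is not isotrivial, then $C=E$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We prove part~1. The vector $b(x)$ splits the mixed Hodge structure of the
$1$-motive at $x$ over~$\R$. Hence the Mumford--Tate group contains the maps
$b(x)+v\mapsto b(x)+(\alpha+\beta J_x)v$, for $\alpha+i\beta$ in~$\C^\times$,
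and these normalise~$\wt N$. Taking $\beta=0$, we see that $\Lie\wt N$ is the
sum of its translations and of the stabiliser of~$b(x)$. This gives the last
assertion. The circle generated by $J_x$ normalises the semi-simple group~$N$,
so it centralises a maximal torus of~$N$. Finally, $K_x$ preserves $\psi$
and~$J_x$.

For part~2, two irreducible submodules with a common weight have the same
highest weight, and all weights have multiplicity one in them. So a weight space
is the multiplicity space of a single irreducible module.

For part~3, the Mumford--Tate group is connected and acts on the semi-simple
algebra~$C$, hence trivially on its centre. So this centre is spanned by flat
rational Hodge classes, and lies in~$E$. A positive involution fixes all central
idempotents.

For part~4, write $J_x=J'+J''$ with $J'\in\Lie N$ and $J''\in C$. If $J'$ were
zero, then $N(\R)$ would be compact, the discrete monodromy group of $V$ finite,
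and $A$ isotrivial. So $J'\neq0$. As $V$ is isotypic over~$\R$, the semi-simple
element $J'$ is non-zero on each irreducible submodule $U$ of~$V_\C$. It has
trace zero there, hence at least two eigenvalues. Since $J_x$ has only two
eigenvalues, $J''$ is scalar on the multiplicity space of~$U$. So $C$ commutes
with every~$J_x$, and $C=E$.
\end{proof}

\section{Small points and the weights of monodromy}\label{sec3}

A sequence that is small for one polarisation is small for all of them. We first
turn this remark into an identity involving the groups~$K_x$.

\begin{Proposition}\label{prop:identity}
Let $p$ be small and non-degenerate. There is a polynomial function $c$ on the
symmetric elements of $E$ with the following property. Let $x$ be a point where
$\partial b$ is injective, and $\tau$ a generator of~$\bigwedge^dI_x$. Then, for
all symmetric $u$ and all $\gamma$ in~$K_x$, acting on $\bigwedge^d\Lie A_x$ by
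their exterior powers,
\begin{equation}\label{eq:identity}
\langle u\tau,\gamma\tau\rangle=c(u)\,\langle\tau,\gamma\tau\rangle\,.
\end{equation}
\end{Proposition}
\begin{proof}
As $\Qbar$ is countable, there is a generic sequence along which the height of
$p$ tends to~$0$. The N\'eron--Tate heights of any two polarisations are bounded
by constant multiples of each other. So equidistribution applies to this one
sequence for every positive symmetric $u$ in~$\End(A)$, and $\omega_u^d$ is a
constant multiple of~$\omega_1^d$. By~(\ref{eq:ratio}), $\det(u|I_x)$ does not
depend on~$x$. Such $u$ are Zariski dense among the symmetric elements of~$E$.
Hence the polynomial $c(u):=\det(u|I_x)$ does not depend on~$x$, and
$\omega_u^d=c(u)\omega_1^d$ for all symmetric~$u$.

For $\gamma$ in $\wt N(\R)$, let $b_\gamma(x,y)$ be the point of intersection of
$\Phi_x$ and~$\gamma\ol{\Phi_y}$. It exists and is unique because the linear
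part of $\gamma$ preserves the hermitian form. In local coordinates put
\[
D_u(x,y,\gamma)=\det\left(\psi\Bigl(u\,\frac{\partial b_\gamma}{\partial x_i},
\frac{\partial b_\gamma}{\partial\ol{y_j}}\Bigr)\right)_{1\leq i,j\leq d}.
\]
For $\gamma=1$, the difference $D_u-c(u)D_1$ is a section of a line bundle on
$\wt X\times\wt X$, holomorphic in $x$ and antiholomorphic in~$y$. We have just
seen that it vanishes on the diagonal, so it vanishes everywhere. Now
$b_{\gamma_\sigma}(x,y)=b(x,\sigma y)$. Therefore
\[
D_u(x,x,\gamma)=c(u)\,D_1(x,x,\gamma)
\]
for all $\gamma$ in the monodromy group. Both sides are rational functions
of~$\gamma$, regular on~$\wt N(\R)$, because $b_\gamma$ solves a linear system
whose coefficients are polynomial in~$\gamma$. So the equality holds on all
of~$\wt N(\R)$.

Take for $\gamma$ an element of~$K_x$, viewed as an affine map fixing $b(x)$ as
in Lemma~\ref{lem:monodromy}. It preserves both $\Phi_x$ and~$\ol{\Phi_x}$.
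Hence $b_\gamma(y,x)=b(y,x)$ and $b_\gamma(x,y)=\gamma b(x,y)$ for all~$y$. So
$D_u(x,x,\gamma)$ is a fixed non-zero multiple of
$\det\langle u\,\partial_ib,\gamma\,\partial_jb\rangle$, and this
gives~(\ref{eq:identity}).
\end{proof}

We extract the extreme term of this identity. Let $S$ be a maximal torus
of~$K_x$, and $\xi$ a real linear form on its characters that separates the
weights of~$\Lie A_x$. Let $L_1,\ldots,L_k$ be the weight spaces in~$\Lie A_x$,
ordered by decreasing values of~$\xi$. They are mutually orthogonal and stable
under~$E$. We define
\[
I_{x,j}:=\text{the projection to $L_j$ of }I_x\cap(L_j\oplus\cdots\oplus L_k)\,.
\]
In particular, $I_{x,1}$ is the projection of $I_x$ to~$L_1$, and
$I_{x,k}=I_x\cap L_k$.

\begin{Proposition}\label{prop:product}
In the situation of Proposition~\ref{prop:identity} we have, for every choice of
$x$, $S$ and~$\xi$,
\begin{equation}\label{eq:product}
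c(u)=\det(u|I_x)=\prod_{j=1}^k\det(u|I_{x,j})\,.
\end{equation}
For a symmetric idempotent~$e$, the dimension of $eI_x$ does not depend on~$x$,
and equals $\sum_j\dim(eI_{x,j})$.
\end{Proposition}
\begin{proof}
Write $\tau=\sum_\lambda\tau_\lambda$ as a sum of weight vectors for~$S$. As $u$
commutes with~$S$ and characters are linearly independent,
(\ref{eq:identity}) gives
$\langle u\tau_\lambda,\tau_\lambda\rangle=c(u)\|\tau_\lambda\|^2$ for
each~$\lambda$. Compute $\tau$ from a basis of $I_x$ in echelon form with
respect to the~$L_j$. The non-zero component $\tau_\lambda$ with the largest
$\xi(\lambda)$ is then the wedge of the leading terms of the basis vectors. It
generates $\bigwedge^d(\bigoplus_jI_{x,j})$, which proves~(\ref{eq:product}).

For any subspace~$I$, the polynomial $t\mapsto\det(1+te\,|\,I)$ has degree
$\dim(eI)$. The last assertion follows by comparing degrees.
\end{proof}

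\begin{Theorem}\label{thm:splitting}
Let $p$ be a small section, degenerate or not. Let $V=V_1\oplus V_2$ be a
decomposition into real $N$-modules with no irreducible constituent in common,
and $e$ the projector onto~$V_1$. Then, for $x$ in a dense open subset
of~$\wt X$,
\[
I_x=eI_x\oplus(1-e)I_x\,.
\]
\end{Theorem}
\begin{proof}
The idempotent $e$ is central in~$C$. By Lemma~\ref{lem:monodromy}, it is a
symmetric element of $E$ and acts as $0$ or $1$ on each~$L_j$. If $p$ is
non-degenerate, Proposition~\ref{prop:product} gives
\[
\dim(eI_x)+\dim((1-e)I_x)=\sum_j\dim(I_{x,j})=\dim(I_x)\,,
\]
which is the assertion.

In general, the decomposition passes to all submodules and quotients of~$V$. So
we may assume that $p$ generates~$A$. Let $B$ attain the minimum
in~(\ref{eq:gao}), and let $p'$ be the tautological section over the smooth
locus of~$X_B$. It is small, and
\[
\ell(p)\leq\dim(B)+\ell(p')\leq\dim(B)+\dim(X_B)=\ell(p)\,.
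\]
Hence $p'$ is non-degenerate, and on a dense open set $I_x$ is the full inverse
image of the corresponding subspace for~$p'$. A dominant base change does not
alter the connected monodromy group. So the first case applies to~$p'$, and
$I_x$ is stable under~$e$.
\end{proof}

\section{Minimal counter-examples have Picard number one}\label{sec4}

We call $p$ \emph{minimal} if it generates~$A$, if $\ell(p)=d<g$, and if for
every non-zero abelian subscheme $B$ the image of $p$ in $A/B$ has Betti rank
$g-\dim(B)$. The last condition says that
\[
I_x+\Lie B_x=\Lie A_x
\]
for general~$x$. We first show that $I_x$ is then in general position also with
respect to subspaces that are not rational. The algebra $E\otimes\C$ acts
$\C$-linearly on~$V_\C$, and preserves all $F_x$ and~$\ol{F_x}$. For $v$ in it,
$\rk(v)$ denotes its rank on~$\Lie A_x$, which does not depend on~$x$.

\begin{Lemma}\label{lem:position}
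Let $p$ be minimal and $v\in E\otimes\C$. Then the maximum over $x$ of
$\dim(vI_x)$ is $\min(d,\rk(v))$.
\end{Lemma}
\begin{proof}
Let $m$ be this maximum. We assume $m<d$ and prove that $m\geq\rk(v)$. By
Baire's theorem there is an $x$ at which $\partial b$ is injective,
$\dim(vI_x)=m$, $\End(A_x)=\End(A)$, and $I_x+\Lie B_x=\Lie A_x$ for all
$B\neq0$. Near~$x$, the classifying map embeds $\wt X$ in $\C^g\times\HH_g$.

The minors of size $m+1$ of the derivative of $v\,b(y,y')$ with respect to $y$
are holomorphic in~$y$, antiholomorphic in~$y'$, and zero on the diagonal. So
they vanish identically, and the holomorphic map
\[
\varphi\colon y\mapsto v\,b(y,x)
\]
has constant rank $m$ near~$x$. Its local fibre $Z$ through $x$ is a manifold of
dimension $d-m>0$. Let $Y$ and $W$ be attached to $Z$ as in~(\ref{eq:AS}). Let
$Y_0\subset\wt X$ be a local analytic branch of $Y$ at $x$ containing~$Z$. Let
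$\wt W$ be an irreducible component of the inverse image of $W$
containing~$Y_0$, and $B$ its abelian subscheme.

By the minimality of~$W$, all elements of $\End(A)$ remain endomorphisms
over~$\wt W$. As $\End(A_x)=\End(A)$, the space $V(B)$ also defines an abelian
subscheme of~$A$. On~$Y_0$ we have $b(y)\equiv b(x)$ modulo~$V(B)$. Since
$\partial b$ is injective and $\dim(Y_0)>0$, it follows that $B\neq0$. Let
$\rho$ be the rank of $v$ on~$\Lie B$; it is the same at all points of~$\wt W$.

For $y$ in $Z$, the vector $b(y,x)$ lies in $\Phi_y$ and in $b(x)+\ker(v)$. So
$v\log p(y)$ is the image in $\Lie A_y$ of the fixed vector~$v\,b(x)$. This is
an algebraic condition on~$\wt W$. The fibres of $\wt W\to\HH_g$ are cosets
of~$\Lie B$, and in each of them the condition defines a set that is empty or of
codimension~$\rho$. Hence $\dim(Z^{\mathrm{Zar}})\leq\dim(W)-\rho$, and
(\ref{eq:AS}) gives
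\begin{equation}\label{eq:lower}
\dim(Y)\geq d-m+\rho\,.
\end{equation}

On the other hand, for $y$ in~$Y_0$, the class of $b(x)$ modulo $V(B)_\C$ lies
in the images of both $\Phi_y$ and~$\ol{\Phi_x}$. By~(\ref{eq:b}) for~$A/B$, it
is the class of~$b(y,x)$. So $\varphi$ is constant on $Y_0$
modulo~$vV(B)_\C$. Since $I_x+\Lie B_x=\Lie A_x$, the map $\varphi$ taken modulo
$vV(B)_\C$ has rank $\rk(v)-\rho$ at~$x$. Therefore
$\dim(Y)\leq d-\rk(v)+\rho$. Together with~(\ref{eq:lower}), this gives
$m\geq\rk(v)$.
\end{proof}

\begin{Theorem}\label{thm:picard}
If $p$ is minimal and small, then $A$ is non-isotrivial and has Picard
number~$1$. In particular, $A$ is simple.
\end{Theorem}
\begin{proof}
Suppose that $A$ is isotrivial, say $A=A_0\times X$. The closure of the image of
$X$ in $A_0$ has a dense set of points of arbitrarily small height, so it is a
torsion coset by~\cite{Zhang}. Its dimension is at most $d<g$, and $p$ does not
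generate~$A$. Hence $A$ is not isotrivial, and $0<d<g$.

Suppose that $C$ has a central idempotent $e\neq0,1$. Then
Theorem~\ref{thm:splitting} and Lemma~\ref{lem:position} give
\[
d=\min(d,\rk(e))+\min(d,g-\rk(e))\,.
\]
Both terms are positive, so neither equals~$d$, and their sum is~$g$. This is a
contradiction. So $C$ is simple, and $E=C$ by Lemma~\ref{lem:monodromy}. We can
identify $E$ with a matrix algebra $\mathrm M_n(\mathbb D)$, where $\mathbb D$
is $\R$, $\C$ or the quaternions, in such a way that the Rosati involution is
the conjugate transpose. We must show that $n=1$, so we assume $n\geq2$.

From now on $x$ ranges over the points where $\partial b$ is injective, and we
use the notation of Proposition~\ref{prop:product}. That proposition and
Lemma~\ref{lem:position} show that
$\sum_j\dim(eI_{x,j})=\min(d,\rk(e))$ for every symmetric idempotent~$e$. As
$d=\sum_j\dim(I_{x,j})$ and $\rk(e)=\sum_j\dim(eL_j)$, we get, for all $x$, $S$
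and~$\xi$:
\begin{equation}\label{eq:alternative}
\begin{aligned}
&\text{if $d\leq\rk(e)$, then $e$ is injective on every $I_{x,j}$;}\\
&\text{if $d\geq\rk(e)$, then $eI_{x,j}=eL_j$ for every $j$.}
\end{aligned}
\end{equation}

\subsubsection*{The case $\mathbb D\neq\R$.}
By Lemma~\ref{lem:monodromy}, each $L_j$ is a simple $E\otimes\C$-module. In the
present case it is therefore isomorphic to $\mathbb D^n$ as an $E$-module. So
each vector in $L_j$ is fixed by an orthogonal projector onto a
$\mathbb D$-line, that is, by a symmetric idempotent $e$ with $\rk(e)=g/n$.

As $d>0$, some $I_{x,j}$ contains a non-zero vector. Choose such an $e$ fixing
it. Then $1-e$ is not injective on~$I_{x,j}$, and (\ref{eq:alternative}) gives
$d>g-g/n$. As $d<g$, some $L_j$ contains a non-zero vector orthogonal
to~$I_{x,j}$. Choose such an $e$ fixing this vector. The vector lies in $eL_j$
and is orthogonal to~$eI_{x,j}$, so (\ref{eq:alternative}) gives $d<g/n$. These
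two inequalities contradict $n\geq2$.

\subsubsection*{The case $\mathbb D=\R$.}
Here $V_\C=U\otimes\C^n$ with $U$ irreducible, and
$\Lie A_x=U_x\otimes\C^n$, where $U_x$ is one of the two eigenspaces of $J_x$
in~$U$. The space $U_x$ is an extreme graded piece of an irreducible
representation, so it is irreducible under the corresponding Levi subgroup, and
hence under~$K_x$. Each $L_j$ is the tensor product of a line in $U_x$
with~$\C^n$. Thus $I_{x,j}$ is given by a subspace $M_j$ of~$\C^n$.

We claim that the $M_j$ lie in a finite set~$\calM$ that does not depend on $x$,
$S$ and~$\xi$. By~(\ref{eq:product}), the polynomial $u\mapsto\det(u|M_j)$
divides~$c$, which leaves finitely many possibilities for it up to scalars. Let
$a=\dim(M_j)$, let $\iota\colon\C^a\to M_j$ be an isometry, and let $\pi$ be a
variable real $a$ by $n$ matrix. Then
$\det(\pi^t\pi\,|\,M_j)=|\det(\pi\iota)|^2$. By unique factorisation, there are
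finitely many possibilities, up to scalars, for the polynomial
$\pi\mapsto\det(\pi\iota)$. Its coefficients are the Pl\"ucker coordinates
of~$M_j$, and the claim follows.

Fix a symmetric idempotent $e\neq0,1$. Suppose first that $d\leq\rk(e)$. Then
$M_1\neq\C^n$ by~(\ref{eq:alternative}). Now $M_1=(\alpha\otimes1)(I_x)$, where
$\alpha$ is the linear form on $U_x$ given by projection to the first weight
line. Conjugating $S$ and~$\xi$, we see that $(\gamma\alpha\otimes1)(I_x)$ is a
proper subspace belonging to~$\calM$, for every $\gamma$ in~$K_x$. The connected
group $K_x$ is not a finite union of proper real analytic subsets. So one proper
subspace $M\in\calM$ contains all these images. The $\gamma\alpha$ span the dual
of~$U_x$, hence $I_x\subset U_x\otimes M$. This is a closed condition on~$x$,
and $\calM$ is finite, so the same $M$ works on a non-empty open set. Let
$v\in\mathrm M_n(\C)$ have kernel~$M$. Then $vI_x=0$ on this open set, hence
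everywhere. As $v\neq0$, this contradicts Lemma~\ref{lem:position}.

Suppose now that $d\geq\rk(e)$. Then $M_k\neq0$. We have
$I_x\cap L_k=w\otimes M_k$, where $w$ spans the last weight line. The same
argument, applied to the vectors~$\gamma w$, gives a non-zero $M\in\calM$ such
that $I_x\supset U_x\otimes M$ on a non-empty open set. Let $v$ have kernel~$M$,
and put $a=\dim(U_x\otimes M)>0$. On this open set
\[
\dim(vI_x)=d-a<\min(d,g-a)=\min(d,\rk(v))\,.
\]
A real analytic family of linear maps has maximal rank on a dense set, so this
again contradicts Lemma~\ref{lem:position}.
\end{proof}

\section{Counter-examples do not move}\label{sec5}

When $A$ has Picard number one, Proposition~\ref{prop:identity} says nothing.
But if $X$ moves in a family, the fibre powers of that family carry many
polarisations. This leads to a uniform lower bound for heights, with no
hypothesis on endomorphisms.

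\begin{Theorem}\label{thm:uniform}
Let $Z$ be a locally closed subvariety of a projective space, $A\to Z$ a
polarised abelian scheme, and $p$ a section, of Betti rank $\ell$ on the smooth
locus of~$Z$. For every $\Delta$ there are an $\varepsilon>0$ and a proper
closed subset $Z'$ of $Z$ with the following property. Let $X\not\subset Z'$ be
a closed subvariety of~$Z$, of degree at most $\Delta$ and dimension less
than~$\ell$, over which $A$ has no non-zero isotrivial factor. Then the
$x\in X(\Qbar)$ with $\hat h(p(x))<\varepsilon$ are not Zariski dense in~$X$.
\end{Theorem}
\begin{proof}
Suppose not. As $\Qbar$ is countable, we get a sequence of such
subvarieties~$X_n$, all of the same dimension $d<\ell$, with two properties:
every proper closed subset of $Z$ contains only finitely many of them, and the
points with $\hat h(p(x))<1/n$ are dense in~$X_n$. Their degrees are bounded, so
they are the fibres, at points~$t_n$, of a family of finite type. Replace the
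parameter space by a minimal closed subset $T$ containing $t_n$ for infinitely
many~$n$, and pass to that subsequence. Then $T$ is irreducible, and $(t_n)$ is
generic in~$T$. After shrinking $T$ and the total space, we have a smooth
morphism $\calX\to T$ of smooth varieties, with geometrically irreducible fibres
of dimension~$d$, and a dominant morphism $\calX\to Z$. For large~$n$, the fibre
at $t_n$ is a dense open subset of~$X_n$.

Let $m\geq1$, and let $\calX^m$ be the $m$-th fibre power of $\calX$ over~$T$.
It is a smooth variety of dimension $md+\dim(T)$. Its $m$ dominant maps to $Z$
give abelian schemes $A_1,\ldots,A_m$, with sections $p_1,\ldots,p_m$, each of
Betti rank~$\ell$. The section $(p_1,\ldots,p_m)$ of the product is small.
Indeed, a proper closed subset of $\calX^m$ contains the fibre at $t_n$ for only
finitely many~$n$, and the points of height less than $m/n$ are dense in that
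fibre.

Let $V_i$ be the homology of~$A_i$. Inside a fibre at some~$t_n$, let the $i$-th
coordinate vary and fix the others. The connected monodromy group of this
subvariety acts trivially on $V_j$ for $j\neq i$. It fixes no non-zero vector
of~$V_i$, because $A$ has no isotrivial factor over~$X_n$. Hence no two of the
$V_i$ have an irreducible constituent in common under the connected monodromy
group of~$\calX^m$. By Theorem~\ref{thm:splitting}, the Betti rank of
$(p_1,\ldots,p_m)$ is the sum of the Betti ranks of the~$p_i$. Therefore
\[
m\ell\leq\dim(\calX^m)=md+\dim(T)\,.
\]
For $m>\dim(T)$ this contradicts $d<\ell$.
\end{proof}

\section{Back to semi-abelian schemes}\label{sec6}

We return to the notation of Section~\ref{sec1}. The toric part is handled by
the following result of Nguyen-Dang, \cite[Theorem~1.3 and Corollary~1.2]{ND}.
This is the step at which Ribet sections have to be excluded.
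\begin{quote}
  If $s$ is small and non-special, and if $\ell(p)=g$, then
  $\dim(X)\geq g+r$ and the torsion values of $s$ are Zariski dense.
\end{quote}

\begin{prf}{Proof of Theorem~\ref{thm:exceptions}}
We prove part~1. Let $s$ be small and non-special, and suppose that the
conclusion of~(B) fails. Then $p$ is small. It generates~$A$, since inverse
images of torsion translates of abelian subschemes are special. By the result
just quoted, $\ell(p)<g$. Among the quotients $A'$ of $A$ in which the image
$p'$ of $p$ satisfies $\ell(p')<\dim(A')$, choose one of least relative
dimension~$g'$. Let $B\subset A'$ attain the minimum in~(\ref{eq:gao})
for~$p'$. The Betti rank of the image of $p'$ in $A'/B$ is at most
\[
\dim(X_B)=\ell(p')-\dim(B)<\dim(A'/B)\,.
\]
So $B=0$, by the choice of~$A'$. Hence the closure $Y$ of the image of $X$ in
$\frA_{g'}$ has dimension $\ell(p')<g'$. Its tautological section is small, and
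it is minimal, again by the choice of~$A'$. By Theorem~\ref{thm:picard}, $A'$ is
simple. So $Y$ is exceptional.

We prove part~2. Over a thin subvariety~$Y$, the tautological section generates,
and the only abelian subschemes are the two trivial ones. By~(\ref{eq:gao}), its
Betti rank is $\min(\dim(Y),g)=\dim(Y)$. So it is minimal. If $Y$ is
exceptional, then Theorem~\ref{thm:picard} applies.

We prove part~3. If it fails, there are distinct thin subvarieties~$Y_n$, of
degree at most $\Delta$ and of the same dimension $d<g$, which carry
non-isotrivial abelian schemes and whose essential minima tend to~$0$. Let $Z$
be a minimal closed subset of $\frA_g$ containing infinitely many of them. It is
irreducible, and $\dim(Z)>d$. Over~$Z$, the abelian scheme is simple and the
tautological section is not torsion, because this is so over some~$Y_n\subset
Z$. By~(\ref{eq:gao}), the Betti rank on $Z$ is $\min(\dim(Z),g)>d$. By
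Theorem~\ref{thm:uniform}, all but finitely many of the $Y_n$ in $Z$ lie in a
proper closed subset of~$Z$. This contradicts the choice of~$Z$. The last
assertion follows from part~2.
\end{prf}

\begin{prf}{Proof of Theorem~\ref{thm:main}}
Suppose that (B) fails, and let $A'$ and $Y\subset\frA_{g'}$ be as in
Theorem~\ref{thm:exceptions}. Then $A'$ is a simple factor of $A$ that is not
isotrivial and has Picard number~$1$. Its number of moduli is at most
$\dim(Y)<g'$. So it satisfies none of the three conditions.
\end{prf}

\begin{Remark}
Theorem~\ref{thm:main} applies, for every toric rank and every extension class,
in the following situations and to their products.
\begin{enumerate}
\item The scheme $A$ is a product of elliptic schemes, for an elliptic scheme is
isotrivial or has one modulus. We thus recover the theorem of~\cite{KuhneRBC},
which we have not used.
\item The scheme $A$ is a power of the universal abelian scheme, or of the
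universal jacobian, and $X$ dominates the corresponding moduli space. From the
square on, these powers admit non-zero antisymmetric morphisms $A^\vee\to A$.
So their Poincar\'e torsors contain Ribet varieties as in \cite[Sections~3
and~5]{BE}.
\item A totally real field of degree $g$ acts on~$A$, and $X$ is arbitrary.
Indeed, let $B^n$ be an isotypic factor with $B$ of Picard number~$1$. Then
$\End(B)\otimes\R$ is a division algebra~$\mathbb D$, and $\R^g$ embeds in
$\mathrm M_n(\mathbb D)$. So $g\leq n$, and $B$ is elliptic.
\end{enumerate}
The first case of~(B) that we leave open is that of a curve $X$ and a
non-isotrivial abelian surface with endomorphism ring~$\Z$. There,
Theorem~\ref{thm:exceptions} allows at most finitely many exceptions in each
degree.
\end{Remark}

\end{document}
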